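\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Sharp thresholds for existence and uniqueness\\
for stochastic Ginzburg-Landau equations\\ with rough initial values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
This article determines the H\"older-Besov regularities $\eta$ of the initial value for which existence, and those for which uniqueness, holds for renormalized stochastic Ginzburg-Landau equations of degree $n$. It covers all degrees in two space dimensions, and the quadratic equation and the $\Phi^4_3$ model in three space dimensions. For odd $n$, every distribution is the initial value of a solution, and uniqueness holds if and only if $\eta>-2/n$. For even $n$, existence for all initial values holds if and only if $\eta>-2/n$, and uniqueness holds if and only if $\eta>-2/(n-1)$. In the scale used by E, Jentzen and Shen, the equations are well posed if and only if $\eta\ge-2/n$.
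\end{abstract}

\section{Introduction}

The subject of this article is the roughness that can be allowed in the initial value of the SPDE
\begin{equation}\label{eq:SPDE}
 dX_t=\Big[AX_t+\sum_{k=0}^n\kappa_k(t)\,\wick{X_t^k}\Big]dt+dW_t,\qquad X_0=\xi,
\end{equation}
on $\T^d=(\R/2\pi\mathbb Z)^d$. Here $A=\Delta-1$, $W$ is a cylindrical Wiener process, and the $\kappa_k$ are deterministic continuous functions with $\kappa_n(0)\ne0$. The first part (Sections~\ref{sec:det} and~\ref{sec:cascade}) studies a deterministic heat equation with distributional coefficients. The second part (Section~\ref{sec:SPDE}) applies the results to three models:
\begin{itemize}
\item[(I)] $d=2$ and $n\ge2$;
\item[(II)] $d=3$ and $n=2$;
\item[(III)] $d=n=3$ with the renormalized nonlinearity $-X^3$, the dynamical $\Phi^4_3$ model.
\end{itemize}
Regularity is measured in two scales. The first is the scale $\cC^\eta=D((-A)^{\eta/2})$ over $C(\T^d)$ of E, Jentzen \& Shen~\cite{EJS}. The second is the usual H\"older-Besov scale $\cB^\eta\supset\cC^\eta$. The stationary Ornstein-Uhlenbeck process $V$ belongs to these spaces for $\eta<1-d/2$, and we always assume this inequality for the state space of \eqref{eq:SPDE}. The three models exhaust the pairs $d,n\ge2$ for which $V$ takes values in $\cC^{-2/n}$.

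By a solution we mean a process that solves \eqref{eq:SPDE} in the usual sense at positive times and converges to $\xi$ as $t\downarrow0$. It is a solution \emph{in} a space if the convergence takes place in that space. No rate is imposed at $t=0$ (see Subsection~\ref{sec:models}).

\emph{In the case $d=2$}, strong solutions were constructed by Da Prato \& Debussche~\cite{DPD}. The two main theorems of \cite{EJS} give local existence and uniqueness for $\xi\in\cC^\eta$ with $\eta>-2/n$, in (I) and in (II). \emph{In the case $d=n=3$}, Hairer~\cite{Hairer} obtained the same threshold $\eta>-2/3$; see also \cite{CC,JP}. Global bounds for the defocusing equations are proved in \cite{MW2,TW,MW3,JP}. The threshold $-2/n$ lies strictly above the scaling exponent $-2/(n-1)$.

\emph{For the cubic equation without noise}, Chevyrev, Oh \& Wang~\cite{COW} proved norm inflation in $\cB^\eta$ for $\eta\le-2/3$, and they noted well-posedness in $B^{-2/3}_{\infty,3}$. Norm inflation excludes a continuous solution map, but it decides neither existence nor uniqueness. Suitable random initial values can be treated below the threshold \cite{HLR,CM}.

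This article settles existence and uniqueness separately. We write $P_t=e^{tA}$.

The first main result, Theorem~\ref{thm:wp}, extends the theorems of \cite{EJS}, and the range of initial values in \cite{Hairer}, to the endpoint space $\cC^{-2/n}$. More generally, it gives local well-posedness for all $\xi$ with
\begin{equation}\label{eq:carleson}
 \sup_{0<t\le1}\ t^{\beta/2}\Big\|\int_0^tP_{t-s}|P_s\xi|^n\,ds\Big\|_\infty<\infty
 \qquad\text{for some }0\le\beta<\frac2{n-1}.
\end{equation}
This class contains every scaling-subcritical Besov space $B^{-2/n}_{p,n}$.

The second main result, Theorem~\ref{thm:odd}, concerns \emph{odd $n$}. For every $\eta\le-2/n$, every $\xi\in\cB^\eta$ is the initial value of infinitely many adapted solutions in $\cB^\eta$ with distinct laws. These solutions can be made to follow, after an arbitrarily short time, the ordinary solution from any other initial value. Thus existence needs no condition on $\eta$, and the condition $\eta>-2/n$ is exactly what uniqueness needs. For $\Phi^4_2$ and $\Phi^4_3$ the solutions are global.

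The third main result, Theorem~\ref{thm:even}, concerns \emph{even $n$}, where the roles are reversed. For $\eta\le-2/n$ a generic $\xi\in\cB^\eta$ has no solution. Uniqueness persists for all $\eta>-2/(n-1)$, and for $-2/(n-1)<\eta\le-2/n$ we characterize the initial values that have a solution. At $\eta=-2/(n-1)$ uniqueness fails, even for $\xi=0$.

Subsection~\ref{sec:summary} summarizes the thresholds and lists what is not decided here.

Several ideas are taken from earlier work. Conditions like \eqref{eq:carleson} go back to Koch \& Tataru~\cite{KT}. For the heat equation without noise, distributional data are treated in Besov-Morrey spaces by Kozono \& Yamazaki~\cite{KY}, and in closely related spaces of Triebel-Lizorkin type by Diebou \& Phuc~\cite{DP}. Critical spaces for reaction-diffusion equations with non-trace-class noise appear in \cite{AGV}. The oscillating profile in Lemma~\ref{lem:osc} is that of \cite{COW}. Non-uniqueness through infinitely many transfers from high to low frequencies was introduced for the Navier-Stokes equations by Coiculescu \& Palasek~\cite{CP} and Cheskidov, Dai \& Palasek~\cite{CDP}. Chen, Liu \& Yin~\cite{CLY} spread each transfer over many frequencies to reach a sharp Besov index, and they prove uniqueness by restarting at positive times. We use both devices. For deterministic equations with a source term, nontrivial solutions with zero initial trace are due to Haraux \& Weissler~\cite{HW} and, at the Fujita exponent, to Torebek~\cite{Torebek}. Those solutions concentrate at points, whereas Lemma~\ref{lem:conc} uses finer and finer clouds of points to reach the critical space for all even $n$. Finally, Dong \& Yamazaki~\cite{DY} prove uniqueness of weak solutions of the deterministic equation with odd damping. The solutions of Theorem~\ref{thm:odd} are of a different kind, since their nonlinearity need not be integrable at $t=0$.

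\subsection{Notation}

Lebesgue measure on $\T^d$ is normalized to have mass one, and $p_t$ is the kernel of $P_t$. We write $Pf$ for $t\mapsto P_tf$ and put $Ig(t)=\int_0^tP_{t-s}g(s)\,ds$. The space $\cB^\eta$ is the closure of the smooth functions in $B^\eta_{\infty,\infty}$, with norm $\|\cdot\|_\eta$. For $\beta>0$ we use the norm
\[
 \|f\|_{-\beta}=\sup_{0<s\le1}s^{\beta/2}\|P_sf\|_\infty .
\]
One has $\cB^{\eta+\eps}\subset\cC^\eta\subset\cB^\eta$ for $\eps>0$. Littlewood-Paley blocks are denoted by $\Delta_j$; see \cite{BCD} for these and for paraproducts. For $h\colon(0,T]\to[0,\infty)$ we set
\[
 [h]_T=\int_0^Th(s)\,ds+\sup_{0<s\le T}s\,h(s).
\]
If $h$ is nonincreasing, then $[h]_T\le2\int_0^Th$.

\section{Heat equations with distributional coefficients}\label{sec:det}

\subsection{Setting and assumptions}\label{sec:setting}

Let $(d,n)$ be as in (I), (II) or (III), and put
\[
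 \mu=\frac2{n-1},\qquad \gamma=\frac54,\qquad
 (\sigma,\rho)=\begin{cases}(\frac1{4n},\frac1{2n})&d=2,\\ (\frac{11}{20},\frac35)&d=3.\end{cases}
\]
Then $\sigma<\rho<2/n$ and $\gamma+\sigma\le9/5$. Let $a\in C([0,\infty)\times\T^d)$, let $Z_0,\dots,Z_{n-1}\in C([0,\infty);\cB^{-\sigma})$, and let $b\in C([0,\infty);(\cB^{-1/10})^d)$ with $b=0$ unless $d=n=3$. If $n$ is even, assume that $a$ depends only on $t$ and that $a(0)>0$. Consider
\begin{equation}\label{eq:PDE}
 \partial_tu=Au+F(u),\qquad F(u)=au^n+G(u),\qquad G(u)=b\cdot\nabla u+\sum_{k=0}^{n-1}Z_ku^k .
\end{equation}
A \emph{solution} on an interval is a continuous $\cB^\gamma$-valued function such that
\[
 u(t)=P_{t-s}u(s)+\int_s^tP_{t-r}F(u)(r)\,dr
\]
for all $s<t$ in the interval. The map $F$ is locally Lipschitz from $\cB^\gamma$ to $\cB^{-\sigma}$, and $\gamma+\sigma<2$. So the usual contraction argument (compare \cite[Section~3.1]{EJS}) gives a unique maximal solution from any element of $\cB^\gamma$ at any starting time. Its lifetime is lower semicontinuous, and it depends continuously on the initial value on compact time intervals. We refer to these facts as the \emph{standard theory}.

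Constants may depend on bounds for the coefficients on $[0,2]$. Hence the estimates in Subsections~\ref{sec:duhamel} and~\ref{sec:local} are uniform under time shifts by at most $1$.

\subsection{Estimates for Duhamel integrals}\label{sec:duhamel}

Let $\|\cdot\|_Y\le\|\cdot\|_\infty$ be a translation invariant norm on $C(\T^d)$ that is monotone in $|g|$. Put
\[
 \|g\|_{\theta,Y}=\sup_j2^{j\theta}\|\Delta_jg\|_Y,\qquad |g|_{t,Y}=\|g\|_Y+t^{\gamma/2}\|g\|_{\gamma,Y},
\]
and write $|g|_t$ when $Y$ is the supremum norm. The proofs of the usual heat and paraproduct estimates use only $\|k*g\|_Y\le\|k\|_{L^1}\|g\|_Y$ and $\|gh\|_Y\le\|g\|_\infty\|h\|_Y$. They therefore hold with constants independent of $Y$. In particular, for $t\le1$ and $0\le\theta\le\gamma$,
\begin{equation}\label{eq:alg}
 |gh|_{t,Y}\lesssim|g|_t|h|_{t,Y},\qquad \|g\|_{\theta,Y}\lesssim t^{-\theta/2}|g|_{t,Y},\qquad \|\nabla g\|_Y\lesssim t^{-1/2}|g|_{t,Y}.
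\end{equation}
Moreover, for $0<\theta<\theta'$, separating the paraproduct in which $Z$ has the higher frequency gives
\begin{equation}\label{eq:para}
 Zg=h_1+h_2,\qquad \|h_1\|_{-\theta,Y}\lesssim\|Z\|_{-\theta}\|g\|_Y,\qquad \|h_2\|_Y\lesssim\|Z\|_{-\theta}\|g\|_{\theta',Y}.
\end{equation}

Fix a large constant $C_0=C_0(d)\ge2$. A \emph{weight} is a nonincreasing function $\omega\colon(0,\infty)\to[1,\infty)$ with $\omega(t/2)\le C_0\omega(t)$. It defines norms
\[
 \|g\|_{Y_t}=\sup_{s\ge0}\frac{\|P_s|g|\|_\infty}{\omega(t+s)},\qquad \tri v_T=\sup_{0<t\le T}|v(t)|_{t,Y_t}.
\]
For $\omega=1$, $Y_t$ is the supremum norm. The definitions give
\begin{equation}\label{eq:weight}
 |g|_t\le\omega(t)|g|_{t,Y_t},\qquad \|P_{(t-s)/2}\,g\|_{Y_t}\le C_0\|g\|_{Y_s}\quad(s<t).
\end{equation}
Finally, put $\nu(\alpha)=(\rho+(n-2)\alpha)/2$. Since $\rho<2/n$, we have
\[
 \nu(\mu)<1,\qquad \nu(2/n)+1/n<1 .
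\]

\begin{lem}[Duhamel estimates]\label{lem:duhamel}
Let $\omega$ be a weight and let $T\le1$. The following hold with constants independent of $\omega$ and $T$.
\begin{enumerate}
\item[(a)] One has $\tri{Ig}_T\lesssim[\|g(s)\|_{Y_s}]_T$ and
\[
 \tri{I(Z_kg)}_T\lesssim[s^{-\rho/2}|g(s)|_{s,Y_s}]_T,\qquad
 \tri{I(b\cdot\nabla g)}_T\lesssim[s^{-3/5}|g(s)|_{s,Y_s}]_T .
\]
\item[(b)] If $2/n\le\alpha\le\mu$ and $|u_i(s)|_s\le Ms^{-\alpha/2}$ for $i=1,2$, then
\[
 \tri{I(G(u_1)-G(u_2))}_T\le C_M\big[s^{-\nu(\alpha)}|u_1(s)-u_2(s)|_{s,Y_s}\big]_T .
\]
\item[(c)] There are $T_0\in(0,1]$ and $\eps_0\in(0,1]$, the latter depending only on $d$, $n$ and $\sup_{[0,2]\times\T^d}|a|$, with the following property. If $T\le T_0$ and $|u_i(s)|_s\le\Psi(s)$, where $\Psi$ is nonincreasing and $\int_0^T\Psi^{n-1}\le\eps_0$, then
\[
 \tri{I(F(u_1)-F(u_2))}_T\le\tfrac12\tri{u_1-u_2}_T .
\]
\end{enumerate}
\end{lem}

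\begin{proof}[Proof of Lemma~\ref{lem:duhamel}]
Put $k(t,s)=(t/(t-s))^{9/10}$. Split $P_{t-s}$ into two halves, and use \eqref{eq:weight} for one half and heat smoothing for the other. This gives
\begin{equation}\label{eq:kernel}
 |P_{t-s}g|_{t,Y_t}\lesssim k(t,s)\|g\|_{Y_s},\qquad
 |P_{t-s}g|_{t,Y_t}\lesssim k(t,s)s^{-\theta/2}\|g\|_{-\theta,Y_s}\quad(0<\theta\le11/20).
\end{equation}
Splitting at $t/2$ shows that $\int_0^tk(t,s)h(s)\,ds\lesssim[h]_T$. Now (a) follows from \eqref{eq:alg} and \eqref{eq:para}, with $(\theta,\theta')=(\sigma,\rho)$ for $Z_k$ and $(\theta,\theta')=(\frac1{10},\frac15)$ for $b$.

For (b), write $u_1^k-u_2^k=q\,(u_1-u_2)$, where $|q(s)|_s\le C_Ms^{-(n-2)\alpha/2}$ for $k<n$. If $b\ne0$, then $\nu(\alpha)\ge\frac3{10}+\frac13>\frac35$. So (a) applies.

For (c), the term $au^n$ contributes at most $C\sup|a|\,[\Psi^{n-1}]_T\tri{u_1-u_2}_T$. Also $\Psi(s)\le s^{-\mu/2}$, so by (b) the term $G$ contributes at most $CT^{1-\nu(\mu)}\tri{u_1-u_2}_T$.
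\end{proof}

\begin{cor}[Conditional uniqueness]\label{cor:unique}
Let $u_1,u_2$ be solutions on $(0,T]$, $T\le1$, with $|u_i(t)|_t\lesssim t^{-\alpha/2}$ for some $\alpha<\mu$. If $\tri{u_1-u_2}_T<\infty$ for some weight, and $u_1(t)-u_2(t)\to0$ in distributions as $t\downarrow0$, then $u_1=u_2$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
Let $s\downarrow0$ in the mild formula. The integral converges absolutely by the preceding proof, so $u_1-u_2=I(F(u_1)-F(u_2))$. Lemma~\ref{lem:duhamel}(c) gives equality near $0$, and the standard theory extends it to $(0,T]$.
\end{proof}

\subsection{Local existence and uniqueness}\label{sec:local}

For $0\le\beta<\mu$ and $T\le1$ define the norm
\[
 K_T(f)=\sup_{0<t\le T}\big(t^{\beta/2}\|I(|Pf|^n)(t)\|_\infty\big)^{1/n}.
\]
Let $\cK_\beta$ be the space of distributions with $K_1(f)<\infty$. Put $\alpha=(2+\beta)/n$, so that $\max(\beta,2/n)\le\alpha<\mu$.

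Let $z=Pf$. By Jensen's inequality, $r\mapsto P_{t-r}|z(r)|^n$ is nonincreasing. Since $p_{t-r}\lesssim p_{2t-r}$ for $r\le t/2$, we obtain pointwise
\begin{equation}\label{eq:jensen}
 t|z(t)|^n\le I(|z|^n)(t)\le2\int_0^{t/2}P_{t-r}|z(r)|^n\,dr\lesssim P_t\big(I(|z|^n)(t)\big).
\end{equation}
In particular $\|z(t)\|_\infty\le t^{-\alpha/2}K_T(f)$ for $t\le T$, and the norms $K_T$ are equivalent to each other. The middle inequality and the $L^{p/n}\to L^\infty$ bound for $P_{t-r}$ also give $B^{-2/n}_{p,n}\subset\cK_{dn/p}$ for $p>dn(n-1)/2$.

\begin{lem}[Endpoint embedding and multipliers]\label{lem:embed}
\leavevmode
\begin{enumerate}
\item[(a)] $\cC^{-2/n}$ embeds continuously in $\cK_0$.
\item[(b)] Let $0<\alpha<\theta<1$. Multiplication by $E\in\cB^\theta$ has norm at most $C\|E\|_\theta$ on $\cB^{-\alpha}$, on $\cC^{-\alpha}$, and on $\cK_\beta$ if $\alpha=(2+\beta)/n$.
\end{enumerate}
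\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Part (a) is the Carleson measure argument of \cite{FS}. Let $f=(-A)^{1/n}h$ with $\|h\|_\infty=1$. Then $z(s)=s^{-1/n}\mathcal Q_sh$, where
\[
 \mathcal Q_s=(-sA)^{1/n}P_s=c\,s^{1/n}\int_0^\infty(P_s-P_{s+r})\,r^{-1-1/n}\,dr .
\]
For $\lambda\le1$ we have $\|\partial_rp_r\|_{L^1}\lesssim1/r$ and $\|\partial_rp_r\|_{L^1(|x|>\lambda)}\lesssim\lambda^{-2}$. So the kernel of $\mathcal Q_s$ is bounded in $L^1$, and its $L^1$ norm outside the ball of radius $\lambda$ is at most $C(s/\lambda^2)^{1/n}$. As $n\ge2$, it follows that $|z(s)|^n\lesssim s^{-1}|\mathcal Q_sh|^2$.

Let $B$ be a ball of radius $\sqrt t$. Apply the spectral theorem to $h1_{2B}$ and the kernel bound to the rest of $h$. This gives
\[
 \int_0^t\!\int_B|z|^n\lesssim\|h1_{2B}\|_{L^2}^2+|B|\int_0^t(s/t)^{2/n}\frac{ds}s\lesssim t^{d/2}.
\]
Now use \eqref{eq:jensen}, cover $\T^d$ by such balls, and sum the Gaussian bound for $p_{t-r}$.

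For (b), let $s\le1$, $r_j=2^{-j}s$ and $T_j=P_{s-r_j}(EP_{r_j}g)$. Then $T_0=EP_sg$ and $T_j\to P_s(Eg)$. Commuting $P_{r_{j+1}}$ with $E$ gives
\[
 \|T_{j+1}-T_j\|_\infty\lesssim r_j^{\theta/2}\|E\|_\theta\|P_{r_{j+1}}g\|_\infty\lesssim r_j^{(\theta-\alpha)/2}\|E\|_\theta\|g\|_{-\alpha}.
\]
Hence $\|P_s(Eg)-EP_sg\|_\infty\lesssim\|E\|_\theta\|g\|_{-\alpha}$. The claims for $\cB^{-\alpha}$ and $\cK_\beta$ follow at once. For $\cC^{-\alpha}$, use $(-A)^{-\alpha/2}=c\int_0^\infty s^{\alpha/2-1}P_s\,ds$ and the exponential decay of $P_s$.
\end{proof}

\begin{prop}[Local existence and uniqueness]\label{prop:local}
Let $0\le\beta<\mu$ and $M\ge1$. There are $\delta,T_M,C_M>0$ such that the following holds for $T\le T_M$ and the weight $\omega(t)=\min(t,T)^{-\beta/2}$. If $K_T(f)\le M$, then there is a solution $u^f=Pf+v$ on $(0,T]$ with
\begin{equation}\label{eq:expansion}
 \tri v_T\le C_M,\qquad \tri{v-I(a(Pf)^n)}_t\le C_Mt^\delta\quad(t\le T).
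\end{equation}
It converges to $f$ in distributions as $t\downarrow0$, it is bounded in $\cK_\beta$, and $f\mapsto u^f(t)$ is Lipschitz in $\cK_\beta$, uniformly in $t\le T$. Every solution that is bounded in $\cK_\beta$ near $0$ and converges to $f$ in distributions coincides with $u^f$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $z=Pf$ and $t\le T$. Since $P_s(I(|z|^n)(t))\le I(|z|^n)(t+s)$, we have
\[
 \|I(|z|^n)(t)\|_{Y_t}\le K_T(f)^n,\qquad \||z(t)|^n\|_{Y_t}\le t^{-1}K_T(f)^n ,
\]
where the second bound uses \eqref{eq:jensen}. Gaussian bounds give $t^{j/2}|\nabla^jz(t)|\lesssim P_t|z(t/2)|$ for $j\le2$, and we have $|g|_{t,Y}\lesssim\|g\|_Y+t\|\nabla^2g\|_Y$. So for $z_i=Pf_i$ and $k\le n$, H\"older's inequality for the kernel of $P_s$ yields
\begin{equation}\label{eq:multi}
 |z_1\cdots z_k|_{t,Y_t}\lesssim t^{-k/n}\prod_iK_T(f_i),\qquad
 \tri{I(az_1\cdots z_n)}_T\lesssim\prod_iK_T(f_i).
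\end{equation}
For the second bound, split the time integral at $t/2$ and apply \eqref{eq:kernel} to both parts.

We solve $v=I(az^n)+I(F(z+v)-az^n)$. The last term is a finite sum of multilinear expressions in $(f,v)$. We have $|z(s)|_s\lesssim s^{-\alpha/2}K_T(f)$ and $|v(s)|_s\le s^{-\alpha/2}\tri v_T$. Hence Lemma~\ref{lem:duhamel}(a) bounds the multilinear norm of each expression, with values in $\tri\cdot_t$, by $C[s^{-\theta}]_t$. Here
\[
 \theta=\begin{cases}
 (n-1)\alpha/2&\text{for }az^jv^{n-j},\ j<n,\\
 \nu(\alpha)&\text{for }Z_kz^jv^{k-j},\ j<k,\text{ and for }b\cdot\nabla v,\\
 \rho/2+(n-1)/n&\text{for }Z_kz^k,\\
 3/5+1/3&\text{for }b\cdot\nabla z .
 \end{cases}
\]
All these exponents are less than $1$. The contraction principle gives $v$, the bounds \eqref{eq:expansion}, and Lipschitz dependence of $v$ on $f$.

Next, $\|v(t)\|_{L^1}\to0$, by \eqref{eq:expansion} and because $|z|^n$ is integrable. Also $K_1(P_tf)\le K_1(f)$. The bound $|P_sg|^n\le(\omega(s)\|g\|_{Y_t})^{n-1}P_s|g|$ gives $K_1(g)\le C_T\|g\|_{Y_t}$. This proves the assertions on convergence, boundedness and dependence.

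Let $u$ be a solution as in the last assertion. Enlarging $M$ and decreasing $T$, we may assume that $K_T(u(s))\le M$ for small $s$. By Corollary~\ref{cor:unique}, $u(s+\cdot)$ is the solution just constructed for the shifted equation and the initial value $u(s)$. Thus $|u(s+t)-P_tu(s)|_{t,Y_t}\le C_M$ for $t\le T$. Letting $s\downarrow0$ gives $\tri{u-Pf}_T\le C_M$, and Corollary~\ref{cor:unique} gives $u=u^f$.
\end{proof}

From now on $u^f$ denotes the maximal extension and $\zeta(f)$ its lifetime. Smooth functions are dense in $\cC^{-2/n}$. Lemma~\ref{lem:embed}(a) and \eqref{eq:expansion} with $\beta=0$ therefore give
\begin{equation}\label{eq:endpoint}
 \|u^f(t)-P_tf\|_\infty\to0,\qquad t^{1/n}|u^f(t)|_t\to0\qquad(t\downarrow0,\ f\in\cC^{-2/n}).
\end{equation}

\subsection{Necessary conditions for even powers}

\begin{lem}[Uniqueness and solvability for even powers]\label{lem:even}
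Let $n$ be even, $0<\beta<\mu$ and $f\in\cB^{-\beta}$. A solution with $u(t)\to f$ in $\cB^{-\beta}$ exists if and only if
\begin{equation}\label{eq:vanish}
 \lim_{t\downarrow0}t^{\beta/2}\|I(|Pf|^n)(t)\|_\infty=0,
\end{equation}
and it then coincides with $u^f$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:even}]
Let $u$ be such a solution. Take $T$ so small that $\|u(t)\|_{-\beta}\le M_0$ and $a\ge a(0)/2$ on $(0,2T]$. Let $s\le T$ and $z=Pu(s)$. Suppose that $K_{T'}(u(s))\le M$ for some $T'\le T\le T_M$. Apply $P_t$ to the expansion \eqref{eq:expansion} of $u(s+t)$. Since $z^n\ge0$, this gives
\[
 \tfrac12a(0)\,t^{\beta/2}\|P_t(I(z^n)(t))\|_\infty\le2M_0+C_MT^\delta\qquad(t\le T').
\]
By \eqref{eq:jensen}, $K_{T'}(u(s))^n\le C_1(M_0+C_MT^\delta)$ with $C_1$ independent of $M$. Choose $M^n=C_1(M_0+1)+1$, and then $T$ with $C_MT^\delta\le1$. The function $T'\mapsto K_{T'}(u(s))$ is continuous and vanishes at $0$, so it cannot reach $M$ on $(0,T]$. Hence $u$ is bounded in $\cK_\beta$ near $0$. Fatou's lemma gives $f\in\cK_\beta$, and Proposition~\ref{prop:local} gives $u=u^f$.

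Note that \eqref{eq:vanish} also implies $f\in\cK_\beta$. So let $f\in\cB^{-\beta}\cap\cK_\beta$ and put $J=I(|Pf|^n)$. By \eqref{eq:expansion} and positivity, $u^f(t)\to f$ in $\cB^{-\beta}$ if and only if $\|J(t)\|_{-\beta}\to0$. The latter implies \eqref{eq:vanish} by \eqref{eq:jensen}. Conversely, assume \eqref{eq:vanish}. Then $s^{\beta/2}P_sJ(t)\le(s+t)^{\beta/2}J(s+t)$ is uniformly small for small $s$ and $t$. For $s$ bounded away from $0$, it is small because $\|J(t)\|_{L^1}\to0$.
\end{proof}

\begin{lem}[Integrability at time zero]\label{lem:integrable}
Let $(d,n)\ne(3,3)$, and let $u$ be a solution with $u(t)\to f$ in distributions. If $n$ is even, then $u\in L^n((0,T)\times\T^d)$ for small $T$. For any $n$, this integrability implies
\begin{equation}\label{eq:necessary}
 \int_0^1\|P_tf\|_{L^1}^n\,dt<\infty .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:integrable}]
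Put $\theta=4\rho/3$, so that $\theta<1$ and $\theta\le1/(n-1)$. For $1\le k<n$ we have $(k-\theta)/(1-\theta)\le n$ and $|x^k-y^k|\lesssim|x-y|^\theta(|x|+|y|)^{k-\theta}$. H\"older's inequality and the description of Besov norms by differences give
\[
 \|u^k\|_{\rho,L^1}\lesssim\|u\|_{3/4,L^1}^\theta\big(1+\|u\|_{L^n}^n\big)^{1-\theta}.
\]
For $0<s<T$ put
\[
 D=1+\int_s^T\|u\|_{L^n}^n,\qquad S=\int_s^T\|u\|_{3/4,L^1},\qquad \Gamma=\int_s^T\|G(u)\|_{-\sigma,L^1}.
\]
By \eqref{eq:para}, $\Gamma\lesssim1+S^\theta D^{1-\theta}$. Averaging the mild formula over starting times in $[s,(s+t)/2]$ gives
\[
 \|u(t)\|_{3/4,L^1}\lesssim(t-s)^{-3/8-1/n}D^{1/n}+\int_s^t(t-r)^{-3/8-\sigma/2}\|F(u)(r)\|_{-\sigma,L^1}\,dr .
\]
Both exponents are at least $-7/8$. Hence $S\lesssim T^{1/8}(D+\Gamma)\lesssim T^{1/8}(D+S)$. For small $T$, and uniformly in $s$, we obtain
\begin{equation}\label{eq:SG}
 S\lesssim T^{1/8}D,\qquad \Gamma\lesssim1+T^{\theta/8}D .
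\end{equation}
If $n$ is even, integrating \eqref{eq:PDE} over $(s,T)\times\T^d$ gives
\[
 \tfrac12a(0)(D-1)\le\Big|\int u(T)\Big|+\Big|\int u(s)\Big|+C(S+\Gamma).
\]
By \eqref{eq:SG}, $D$ stays bounded as $s\downarrow0$ if $T$ is small.

Whenever $D$ stays bounded, \eqref{eq:SG} shows that $\|F(u)\|_{-\sigma,L^1}$ is integrable on $(0,T)$. Then $Pf=u-IF(u)$, and
\[
 \|IF(u)(t)\|_{L^1}\lesssim\int_0^t(t-r)^{-\sigma/2}\|F(u)(r)\|_{-\sigma,L^1}\,dr .
\]
The right side belongs to $L^n(0,T)$ because $n\sigma<2$. This proves \eqref{eq:necessary}.
\end{proof}

\section{Small perturbations with a prescribed effect}\label{sec:cascade}

We keep the setting of Subsection~\ref{sec:setting}. Put $\beta_*=2/n$ for odd $n$ and $\beta_*=\mu$ for even $n$, and let
\[
 \langle g\rangle_t=\|g\|_{-\beta_*}+t^{\beta_*/2}|g|_t .
\]
Let $f$ and $f^N$, $N\in\N$, belong to $\cC^{-2/n}$. We say that $(f^N)$ \emph{imitates $f$ at cost $c$} if the following holds for every $0<T<\zeta(f)$: one has $\zeta(f^N)>T$ for large $N$, $u^{f^N}\to u^f$ in $\cB^\gamma$ locally uniformly on $(0,T]$, and
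\[
 \limsup_{N\to\infty}\sup_{0<t\le T}\langle u^{f^N}(t)-u^f(t)\rangle_t\le c .
\]
By the standard theory it suffices to check this for one $T$. The sequences constructed below imitate $f$ without converging to $f$, even in distributions.

\subsection{Approximate solutions}

\begin{lem}[A criterion for imitation]\label{lem:criterion}
Let $f\in\cC^{-2/n}$, $u=u^f$ and $0<T<\min(T_0,\zeta(f))$. Let $h_N\in C(\T^d)$, $q_N\in C([0,1]\times\T^d)$ and $e_N=Ph_N+Iq_N$. Let $\omega_N$ be bounded weights with $\sup_N\sup_{s\le1}s^{\beta_*/2}\omega_N(s)<\infty$, and use $\omega_N$ in the norms $Y_t$ and $\tri\cdot$. Assume the following for some $\alpha\in[2/n,\mu]$ and $M>0$.
\begin{enumerate}
\item[(A1)] The $q_N$ are bounded in $L^1$ and tend to $0$ uniformly on $[s,1]\times\T^d$ for each $s>0$. Moreover $h_N+\int_0^1q_N(s)\,ds\to0$ in distributions.
\item[(A2)] On $(0,T]$ one has $|u(s)|_s+|e_N(s)|_s+\omega_N(s)\le\Psi_N(s)\le Ms^{-\alpha/2}$, where $\Psi_N$ is nonincreasing and $\int_0^T\Psi_N^{n-1}\le\eps_0$.
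\item[(A3)] With $g_N=a((u+e_N)^n-u^n)-q_N$, the functions
\[
 j_N(s)=\|g_N(s)\|_{Y_s}+s^{-\nu(\alpha)}|e_N(s)|_{s,Y_s}
\]
satisfy $\lim_{t\downarrow0}\sup_N[j_N]_t=0$.
\end{enumerate}
Then $(f+h_N)$ imitates $f$ at cost $\limsup_N\sup_{t\le T}\langle e_N(t)\rangle_t$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
Fix $t_0>0$. For $t\ge t_0\ge2\delta$ write
\[
 e_N(t)=P_t\Big(h_N+\int_0^\delta q_N\Big)+\int_0^\delta(P_{t-s}-P_t)q_N(s)\,ds+\int_\delta^tP_{t-s}q_N(s)\,ds .
\]
By (A1), the first and third terms tend to $0$ in $\cB^\gamma$, and the second is $O(\delta)$ uniformly in $N$. So $e_N\to0$ in $\cB^\gamma$, and hence $j_N\to0$, locally uniformly on $(0,T]$. With (A3) this gives $[j_N]_T\to0$.

By Lemma~\ref{lem:duhamel}(a),(b), the error $J_N=I(F(u+e_N)-F(u)-q_N)$ satisfies $\tri{J_N}_t\lesssim[j_N]_t$. For large $N$, (A2) and Lemma~\ref{lem:duhamel}(c) show that
\[
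 v\mapsto J_N+I\big(F(u+e_N+v)-F(u+e_N)\big)
\]
is a contraction of the unit ball of $\tri\cdot_T$. Its fixed point satisfies $\tri{v_N}_t\le2\tri{J_N}_t$ for $t\le T$.

The function $u+e_N+v_N$ is a solution. Since $\omega_N$ is bounded, it is bounded in $\cK_0$ near $0$ and converges to $f+h_N$. So it equals $u^{f+h_N}$ by Proposition~\ref{prop:local}. Finally, the assumption on the weights gives $\sup_{t\le T}\langle v_N(t)\rangle_t\lesssim\tri{v_N}_T\to0$.
\end{proof}

\subsection{Oscillating perturbations for odd powers}

For odd $n$ put
\[
 H(\tau,y)=e^{-\tau}\cos y+e^{-(n-1)^2\tau}\cos((n-1)y),\qquad \lambda_n=\int_0^\infty\!\int_\T H(\tau,y)^n\,dy\,d\tau .
\]
The Fourier coefficients of $H$ are nonnegative, and $n-1$ copies of the frequency $1$ cancel one copy of the frequency $-(n-1)$. Hence $\lambda_n>0$.

\begin{lem}[Oscillations replace a given function]\label{lem:osc}
Let $n$ be odd, let $f\in\cC^{-2/n}$, let $\phi$ be a trigonometric polynomial, and put $w_N(x)=N^{2/n}\phi(x)H(0,Nx_1)$. Then
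\[
 f-\lambda_na(0)\phi^n+w_N
\]
imitates $f$ at cost $C(\|\phi\|_\infty+\|\phi\|_\infty^n)$, where $C$ does not depend on $f$ or $\phi$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:osc}]
Let $g=\lambda_na(0)\phi^n$ and $z_N=Pw_N$. We apply Lemma~\ref{lem:criterion} with $\omega_N=1$, $\alpha=2/n$, $h_N=w_N-g$ and $q_N=az_N^n$. Let $\deg\phi$ be the largest modulus of a frequency of $\phi$. For $N\ge2\deg\phi$, the spectrum of $w_N$ lies in the annulus with radii $N/2$ and $nN$. Therefore
\begin{equation}\label{eq:zN}
 \|w_N\|_{-2/n}\lesssim\|\phi\|_\infty,\qquad |z_N(t)|_t\lesssim\|\phi\|_\infty N^{2/n}e^{-cN^2t}\lesssim\|\phi\|_\infty t^{-1/n}.
\end{equation}
Write $e_N=z_N+y_N$ with $y_N=Iq_N-Pg$. Lemma~\ref{lem:duhamel}(a) gives $|y_N(t)|_t\lesssim\|\phi\|_\infty^n$. This yields the stated cost. With \eqref{eq:endpoint} it also yields (A2), for $\Psi_N(s)=Ms^{-1/n}$ and small $T$.

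Inspecting the finitely many Fourier modes shows that
\[
 N^{-2/n}z_N(\tau/N^2,x)-\phi(x)H(\tau,Nx_1)\to0,
\]
uniformly in $x$ and locally uniformly in $\tau$. Substitute $s=\tau/N^2$, and use \eqref{eq:zN} and the Riemann-Lebesgue lemma. This gives $\int_0^1q_N\,ds\to g$ in distributions. Since $w_N\to0$ in distributions, (A1) follows.

Finally, $g_N=a((u+z_N+y_N)^n-u^n-z_N^n)$. Every monomial in this expression contains $y_N$, or contains both $u$ and $z_N$. Hence
\[
 \|g_N(s)\|_\infty\lesssim s^{-1+1/n}+\big(s^{1/n}\|u(s)\|_\infty\big)\,s^{-1}(N^2s)^{1/n}e^{-cN^2s}.
\]
By \eqref{eq:endpoint} the bracket tends to $0$ as $s\downarrow0$. Together with $\nu(2/n)+1/n<1$, this proves (A3).
\end{proof}

\subsection{Concentrating perturbations for even powers}

For even $n$, oscillations cannot create the negative part of a further oscillation, so Lemma~\ref{lem:osc} cannot be iterated. Instead we replace a nonnegative function by nonnegative bumps of smaller total mass. The nonlinearity restores the missing mass almost instantly.

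\begin{lem}[Concentration replaces a nonnegative function]\label{lem:conc}
Let $n$ be even. There are $\eps_1,c,C>0$, depending only on $d$, $n$ and $a$, with the following property. For $0<\eps\le\eps_1$ and smooth $\psi\ge0$ there are smooth $w_N\ge0$, depending only on $\psi$, $\eps$ and $a(0)$, such that
\begin{equation}\label{eq:shrink}
 \limsup_{N\to\infty}\|w_N\|_{-\mu}\le\max\Big(\eps,\frac{\|\psi\|_{-\mu}}{1+c\eps^{n-1}}\Big).
\end{equation}
For every $f\in\cC^{-2/n}$, the sequence $(f+w_N)$ imitates $f+\psi$ at cost $C(\eps+\|\psi\|_{-\mu})$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
\emph{Step 1: one bump.} Put $a_0=a(0)$ and $r=1/N$, and define $m=m_N$ by
\[
 m^{n-1}\int_0^1p_{t+r}(0)^{n-1}\,dt=\eps^{n-1}.
\]
Since $d(n-1)\ge2$, the integral diverges as $N\to\infty$, so $m\to0$. We consider only large $N$. Let $\Theta$ solve $\partial_t\Theta=A\Theta+a_0\Theta^n$ with $\Theta(0)=mp_r$. If $2^na_0\eps_1^{n-1}\le1$, then $2mp_{t+r}$ is a supersolution of the integral equation, as in Weissler~\cite{Weissler}. Monotone iteration gives
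\[
 mp_{t+r}\le\Theta(t)\le2mp_{t+r}\qquad(0\le t\le1).
\]
Write $\Theta(0)+a_0\int_0^1\Theta^n\,dt=\bar m\chi_N$, where $\chi_N$ is a probability density. Since $\int p_t^n\asymp p_t(0)^{n-1}$ for $t\le2$, we have
\begin{equation}\label{eq:mass}
 m(e^{-r}+c\eps^{n-1})\le\bar m\le2m .
\end{equation}
Moreover $\chi_N\lesssim p_r+m^{n-1}\int_0^1p_{t+r}^n\,dt$, which tends to $0$ uniformly away from the origin. Thus $\chi_N\to\delta_0$.

\emph{Step 2: many bumps.} Choose finite $\ell$-separated sets $\Lambda_N\subset\T^d$, with $\ell^d\asymp m/(1+\|\psi\|_\infty)$, such that
\[
 \pi_N=\bar m\sum_{y\in\Lambda_N}\delta_y\to\psi\quad\text{weakly as measures}.
\]
To obtain them, start from a grid of spacing $\ell$ with more than $2\|\psi\|_\infty/\bar m$ points. Partition $\T^d$ into cubes $Q$ of side about $\sqrt\ell$, and keep $\lfloor\bar m^{-1}\int_Q\psi\rfloor$ grid points in each $Q$.

Let $y(x)$ be a point of $\Lambda_N$ nearest to $x$. Every other $y\in\Lambda_N$ has distance at least $\ell/2$ from $x$. For such $y$, $p_t(x-y)$ is bounded by a constant times the average of the heat kernel at time $4t$ over the ball $B(x-y,\ell/2)$. These balls are disjoint. Hence there is $L\ge1+\|\psi\|_\infty$, independent of $N$, with
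\begin{equation}\label{eq:others}
 m\sum_{y\ne y(x)}p_t(x-y)\le L\qquad(t>0).
\end{equation}
Define
\[
 w_N=m\sum_{y\in\Lambda_N}p_r(\cdot-y),\qquad z_N=\sum_{y\in\Lambda_N}\Theta(\cdot,\cdot-y),\qquad q_N=a_0\sum_{y\in\Lambda_N}\Theta(\cdot,\cdot-y)^n ,
\]
and $\omega_N(t)=L+mp_{t+r}(0)$. This is a bounded weight if $C_0$ was chosen large enough. For $t\le1$ we have $z_N=Pw_N+Iq_N$ and
\begin{equation}\label{eq:bumps}
 z_N(t)\le2P_tw_N,\qquad \omega_N(t)\le L+\eps t^{-\mu/2},\qquad 0\le a_0z_N^n-q_N\le2na_0Lz_N^{n-1}.
\end{equation}
The last bound follows from \eqref{eq:others}, which also gives $P_tw_N\le\omega_N(t)$ for all $t$.

For $s\le s_0$ we therefore have $s^{\mu/2}P_sw_N\le\eps+Ls_0^{\mu/2}$. For $s\in[s_0,1]$ we have $P_sw_N=(m/\bar m)P_{s+r}\pi_N$, and $P_{s+r}\pi_N\to P_s\psi$ uniformly. Use \eqref{eq:mass} and let $s_0\downarrow0$. This proves \eqref{eq:shrink}.

\emph{Step 3: imitation.} We apply Lemma~\ref{lem:criterion} to $u=u^{f+\psi}$, with $\alpha=\mu$ and $h_N=w_N-\psi$. Then $e_N=z_N-P\psi$. We have $w_N+\int_0^1q_N=\chi_N*\pi_N\to\psi$, and $q_N\le a_0\|\Theta\|_\infty^{n-1}z_N\to0$ uniformly on $[s,1]\times\T^d$. So (A1) holds.

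Take $T$ with $LT^{\mu/2}\le\eps$. Then $\|\omega_N\|_{L^{n-1}(0,T)}\le2\eps$, and $t^{\mu/2}\omega_N(t)\le2\eps$ on $(0,T]$. By \eqref{eq:bumps},
\[
 \|h_N\|_{Y_0}\le2,\qquad \|z_N(s)\|_{Y_s}\le2,\qquad \|q_N(s)\|_{Y_s}\le2^na_0\omega_N(s)^{n-1}.
\]
Hence \eqref{eq:kernel} and Lemma~\ref{lem:duhamel}(a) give $\tri{e_N}_T\le C_1$, where $C_1$ depends only on $d$, $n$ and $a_0$. So (A2) holds with
\[
 \Psi_N(s)=M_1s^{-1/n}+(C_1+1)\omega_N(s)
\]
for a suitable $M_1$, if first $\eps_1$ and then $T$ are small enough. The choice of $\eps_1$ involves only $C_1$ and $\eps_0$.

For (A3), write
\[
 g_N=a\big((u+e_N)^n-u^n-e_N^n\big)+a(e_N^n-z_N^n)+(a_0z_N^n-q_N)+(a-a_0)z_N^n .
\]
In each product, measure one factor $e_N$, $z_N$ or $P\psi$ in $Y_s$ and the others in the supremum norm. The first term is $O(s^{-1/n-(n-2)/(n-1)})$. The second and third are $O(\omega_N^{n-2})$, by the boundedness of $P\psi$ and by \eqref{eq:bumps}. Thus, uniformly in $N$,
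\[
 \|g_N(s)\|_{Y_s}\lesssim s^{-1+\frac1{n(n-1)}}+|a(s)-a_0|\,\omega_N(s)^{n-1}.
\]
Since $a$ is continuous, $[\omega_N^{n-1}]_T$ is bounded and $\nu(\mu)<1$, (A3) follows. Finally,
\[
 \langle e_N(t)\rangle_t\le2\|w_N\|_{-\mu}+\|\psi\|_{-\mu}+2C_1\eps\qquad(t\le T),
\]
and \eqref{eq:shrink} gives the stated cost.
\end{proof}

\section{Stochastic Ginzburg-Landau equations}\label{sec:SPDE}

\subsection{Setting and reduction to random coefficients}\label{sec:models}

Let $W$ be a two-sided cylindrical Wiener process with respect to a complete filtration $(\cF_t)$, and let $V_t=\int_{-\infty}^tP_{t-s}\,dW_s$. In each model, a substitution
\[
 X=R+Eu
\]
turns \eqref{eq:SPDE} into \eqref{eq:PDE} with adapted random coefficients. We use the following known constructions.

\emph{In case (I)}, the Wick powers $\wick{V^k}$ have continuous paths in $\cB^{-\eps}$ for all $\eps>0$ \cite{DPD,EJS}. Take $R=V$, $E=1$, $a=\kappa_n$ and $Z_k=\sum_{j=k}^n\binom jk\kappa_j\wick{V^{j-k}}$.

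\emph{In case (II)}, $V$ and $\wick{V^2}$ have continuous paths in $\cB^{-1/2-\eps}$ and $\cB^{-1-\eps}$, respectively \cite{EJS}. Put $Q=I(\kappa_2\wick{V^2})$, which is continuous in $\cB^{1-\eps}$. Take $R=V+Q$, $E=1$, $a=\kappa_2$ and
\[
 Z_1=2\kappa_2R+\kappa_1,\qquad Z_0=\kappa_2(2VQ+Q^2)+\kappa_1R+\kappa_0 .
\]

\emph{In case (III)}, we use the transformation of Jagannath \& Perkowski~\cite[Section~2]{JP}, with the auxiliary processes started at time $-1$. It provides adapted processes $Q_2,Q$, continuous in $\cB^{1-\eps}$, a process $Q_3$, continuous in $\cB^{1/2-\eps}$, and processes $Z_0,Z_1,Z_2$, continuous in $\cB^{-1/2-\eps}$. With
\[
 E=e^{-3Q_2},\qquad R=V-Q_3+EQ,\qquad a=-E^2,\qquad b=-6\nabla Q_2,
\]
the renormalized $\Phi^4_3$ dynamics is $X=R+Eu$, where $u$ solves \eqref{eq:PDE}.

If $n$ is even and $\kappa_n(0)<0$, we also replace $u$ by $-u$. To keep the notation light, we assume that $\kappa_n(0)>0$ for even $n$. After discarding one null set, the assumptions of Subsection~\ref{sec:setting} hold for every realization. Moreover $a(0)$ vanishes nowhere, $R-V$ is a continuous function, and $E$ and $E^{-1}$ are continuous in $\cB^\theta$ for all $\theta<1$.

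A \emph{solution with initial value $\xi$} is a path $X=R+Eu$ such that $u$ solves \eqref{eq:PDE} on an interval $(0,\tau)$ and $X_t\to\xi$ in distributions as $t\downarrow0$. It is \emph{maximal} if $u$ cannot be continued past $\tau$. Throughout, $\cX$ denotes one of the spaces $\cB^\eta$ or $\cC^\eta$ with $\eta<1-d/2$. We call $X$ a solution \emph{in $\cX$} if $X_t\to\xi$ in $\cX$, that is, if $X\in C([0,\tau);\cX)$.

By Schauder estimates, the solutions of \cite{EJS} are solutions in this sense. Conversely, in (I) and (II) every solution satisfies the mild formula from time $0$, with the time integral read as $\lim_{s\downarrow0}\int_s^t$.

\subsection{Well-posedness at and beyond the endpoint}

\begin{thm}[Local well-posedness]\label{thm:wp}
Consider (I), (II) or (III).
\begin{enumerate}
\item[(i)] Let $0\le\beta<2/(n-1)$. Every $\xi\in\cK_\beta$ is the initial value of exactly one maximal solution $X^\xi$ that is bounded in $\cK_\beta$ near $t=0$. On each ball of $\cK_\beta$, the map $\xi\mapsto X_t^\xi\in\cK_\beta$ is Lipschitz, uniformly for small $t$. If $\xi$ is $\cF_0$-measurable, then $X^\xi$ is adapted.
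\item[(ii)] Let $\cX=\cC^\eta$ with $\eta\ge-2/n$, or $\cX=\cB^\eta$ with $\eta>-2/n$. For every $\xi\in\cX$, the path $X^\xi$ is the unique maximal solution in $\cX$ with initial value $\xi$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
The process $R$ is continuous in $\cX$, and in $\cC^{-2/n}\subset\cK_0\subset\cK_\beta$. Put $f=E_0^{-1}(\xi-R_0)$. By Lemma~\ref{lem:embed}(b), $X$ is bounded in $\cK_\beta$ near $0$ if and only if $u$ is. In case (III), bounded subsets of $\cK_\beta$ are relatively compact in $\cB^{-\theta}$ for some $\theta<1$. So in all cases, under this bound, $X_t\to\xi$ is equivalent to $u(t)\to f$.

Part (i) now follows from Proposition~\ref{prop:local}, with $X^\xi=R+Eu^f$. The solution is adapted because the iteration and the continuation use only the coefficients up to the current time.

In (ii) we have $\cX\subset\cC^{-2/n}\subset\cK_0$, which gives uniqueness. By \eqref{eq:endpoint}, $u^f(t)\to f$ in $\cX$, and Lemma~\ref{lem:embed}(b) gives $X^\xi_t\to\xi$ in $\cX$.
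\end{proof}

\subsection{Infinite iteration of perturbations}

The next lemma combines infinitely many perturbations from Section~\ref{sec:cascade}. The frequencies are deterministic, which keeps the limit adapted.

\begin{lem}[Iteration]\label{lem:iterate}
Let $k_0\ge2$, and let $f_{k_0}\in\cC^{-2/n}$ be $\cF_0$-measurable. Suppose that at each step $k\ge k_0$ we are given an $\cF_0$-measurable sequence $(f_k^N)_N$ that almost surely imitates $f_k$ at a possibly random cost $c_k$. Put $f_{k+1}=f_k^{N_k}$. Assume that the deterministic integers $N_k$ are chosen successively large enough, that $c_k\to0$ almost surely, and that
\[
 R_0+E_0f_k\to\xi\quad\text{almost surely in a space }\cX\supset\cB^{-\beta_*}.
\]
Then there is an adapted maximal solution $X=R+Eu$ in $\cX$ with initial value $\xi$ and $|u(t)|_t=o(t^{-\beta_*/2})$. With probability at least $1-2^{2-k_0}$,
\begin{equation}\label{eq:close}
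 \|u(t)-u^{f_{k_0}}(t)\|_\gamma\le2^{1-k_0}\quad\text{for }2^{-k_0}\le t\le(1-2^{1-k_0})\min(\zeta(f_{k_0}),k_0).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:iterate}]
Write $u_k=u^{f_k}$, $\zeta_k=\zeta(f_k)$ and $\theta_k=(1-2^{-k})\min(\zeta_k,k)$. Given $f_k$, choose a deterministic $t_k\in(0,2^{-k})$, smaller than the previous one, such that with probability at least $1-2^{-k}$
\begin{equation}\label{eq:Ak}
 t_k<\theta_k,\qquad \sup_{t\le t_k}\big(\|E_tu_k(t)-E_0f_k\|_{-\beta_*}+t^{\beta_*/2}|u_k(t)|_t\big)\le2^{-k}.
\end{equation}
This is possible by \eqref{eq:endpoint}. For all large $N_k$, imitation gives, with probability at least $1-2^{-k}$,
\begin{equation}\label{eq:Bk}
 \zeta_{k+1}>\theta_k,\qquad \sup_{t_k\le t\le\theta_k}\|u_{k+1}-u_k\|_\gamma\le2^{-k},\qquad \sup_{t\le\theta_k}\langle u_{k+1}-u_k\rangle_t\le c_k+2^{-k}.
\end{equation}
By the Borel-Cantelli lemma, almost surely both statements hold for all $k\ge k_1$, with a random $k_1$. With probability at least $1-2^{2-k_0}$ one can take $k_1=k_0$.

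For $k\ge k_1$ we have $\theta_{k+1}\ge(1-2^{-k-1})\theta_k$. Hence
\[
 \theta=\inf_{k\ge k_1}\theta_k\ge(1-2^{-k_1})\theta_{k_1}>0 .
\]
By \eqref{eq:Bk}, $u_k$ converges in $\cB^\gamma$, locally uniformly on $(0,\theta]$, to a solution $u$. Summing \eqref{eq:Bk} proves \eqref{eq:close}.

Extend $u$ maximally, with lifetime $\tau$. By the standard theory, the convergence holds locally uniformly on $(0,\tau)$. Up to a null set, $\{\tau>t\}$ is therefore the event that $\zeta_k>t$ for large $k$ and that $(u_k)$ converges locally uniformly on $(0,t]$. This event belongs to $\cF_t$, and on it $u(t)=\lim u_k(t)$. So $u$ is adapted.

For large $k$ and $t\in[t_{k+1},t_k]$ we have $\|u(t)-u_{k+1}(t)\|_\gamma\le2^{-k}$. Combining this with \eqref{eq:Ak}, \eqref{eq:Bk} and Lemma~\ref{lem:embed}(b) gives
\[
 \|E_tu(t)-E_0f_k\|_{-\beta_*}+t^{\beta_*/2}|u(t)|_t\lesssim c_k+2^{-k}.
\]
Since $R$ is continuous in $\cX$, the remaining assertions follow.
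\end{proof}

\subsection{SPDEs of odd degree}

\begin{thm}[Existence and non-uniqueness for every initial value]\label{thm:odd}
Consider (I) with odd $n$, or (III). Let $\cX=\cB^\eta$ with $\eta\le-2/n$, or $\cX=\cC^\eta$ with $\eta<-2/n$. Let $\xi\in\cX$ and $\xi'\in\cC^{-2/n}$ be $\cF_0$-measurable. Then there are adapted maximal solutions $X^{(k)}$, $k\ge2$, in $\cX$ with initial value $\xi$ such that, almost surely,
\begin{enumerate}
\item[(i)] $\|X^{(k)}_t-V_t\|_\infty=o(t^{-1/n})$ as $t\downarrow0$, for each $k$;
\item[(ii)] on every compact subinterval of $(0,\tau')$, where $\tau'$ is the lifetime of $X^{\xi'}$, the solution $X^{(k)}$ exists for large $k$ and $\|X^{(k)}_t-X^{\xi'}_t\|_\infty\to0$ uniformly.
\end{enumerate}
In particular, $\xi$ is the initial value of infinitely many adapted solutions in $\cX$ with distinct laws.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
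Fix $k_0$, and put $f_{k_0}=E_0^{-1}(\xi'-R_0)$ and $\xi_k=R_0+E_0f_k$. We apply Lemma~\ref{lem:iterate}, grouping the steps into blocks $j=1,2,\dots$.

Since $n$ is odd and $E_0a(0)$ vanishes nowhere, the functions $\lambda_nE_0a(0)\phi^n$ are dense in $C(\T^d)$, and hence in $\cX$, when $\phi$ runs through the trigonometric polynomials with rational coefficients. Fix an enumeration of these polynomials. If block $j$ starts at step $k$, let $\phi$ be the first one with
\[
 \|\xi_k-\lambda_nE_0a(0)\phi^n-\xi\|_\cX\le2^{-j}.
\]
Let $\ell\ge1$ be the least integer with $\ell^{-1/n}\|\phi\|_\infty\le2^{-j}$. The block consists of $\ell$ applications of Lemma~\ref{lem:osc}, each with the polynomial $\ell^{-1/n}\phi$. All these choices are $\cF_0$-measurable, and the costs in block $j$ are at most $C2^{-j}$.

At each step $i$ we require in addition that $N_i\ge2N_{i-1}$, and that with probability at least $1-2^{-i}$ the number $N_i$ is at least twice the degree of the current polynomial. Almost surely, for large $j$, the perturbations $w_i$ added in block $j$ then have their spectra in the annuli with radii $N_i/2$ and $nN_i$. Each Littlewood-Paley block meets a bounded number of these annuli. By \eqref{eq:zN}, every partial sum of these $w_i$ has norm at most $C2^{-j}$ in $\cB^{-2/n}$.

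After $l\le\ell$ steps of the block we have
\[
 \xi_{k+l}=\xi_k-\frac l\ell\,\lambda_nE_0a(0)\phi^n+E_0\sum_{i=k}^{k+l-1}w_i .
\]
By convexity and Lemma~\ref{lem:embed}(b),
\[
 \|\xi_{k+l}-\xi\|_\cX\le\|\xi_k-\xi\|_\cX+C2^{-j},\qquad \|\xi_{k+\ell}-\xi\|_\cX\le C2^{-j}.
\]
Thus $\xi_k\to\xi$ almost surely. Lemma~\ref{lem:iterate} gives a solution $X^{(k_0)}$ satisfying (i). Assertion (ii) follows from \eqref{eq:close} and the Borel-Cantelli lemma.

For the last assertion, fix $J\in\N$ and take for $\xi'$ the constants $\int\xi+j$, $j=1,\dots,J$. Choose first $t$ small and then $k$ large. We obtain $J$ solutions, the $j$-th of which exists at time $t$ and satisfies $|\int(X_t-X_0)-j|<\frac12$ with probability greater than $\frac12$. Their laws are distinct, and $J$ is arbitrary.
\end{proof}

Every distribution on $\T^d$ belongs to some $\cB^\eta$, so Theorem~\ref{thm:odd} covers all distributions. In (III), and in (I) with constant coefficients and $\kappa_n<0$, solutions do not explode at positive times \cite{JP,MW2,TW}. The solutions of Theorem~\ref{thm:odd} are then global.

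By (i), $X-V$ belongs to $L^p((0,T);L^\infty)$ for all $p<n$ and small $T$. In case (I) this cannot in general be improved to $X-V\in L^n((0,T)\times\T^2)$. By Lemma~\ref{lem:integrable}, the initial value $\xi_*$ in \eqref{eq:xistar} below has no solution with that property.

\subsection{SPDEs of even degree}

\begin{thm}[Non-existence and the uniqueness threshold]\label{thm:even}
Consider (I) with even $n$, or (II).
\begin{enumerate}
\item[(i)] Let $-2/(n-1)<\eta\le-2/n$. Every $\xi\in\cB^\eta$ is the initial value of at most one maximal solution in $\cB^\eta$. Such a solution exists if and only if
\[
 \lim_{t\downarrow0}t^{-\eta/2}\Big\|\int_0^tP_{t-s}(P_s\xi)^n\,ds\Big\|_\infty=0 .
\]
\item[(ii)] Let $\cX=\cB^\eta$ with $\eta\le-2/n$, or $\cX=\cC^\eta$ with $\eta<-2/n$. Outside a deterministic meagre subset of $\cX$, no $\xi\in\cX$ is the initial value of a solution, on any time interval.
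\item[(iii)] Every $\cF_0$-measurable $\xi\in\cC^{-2/n}$ is the initial value of infinitely many adapted solutions in $\cB^{-2/(n-1)}$ with distinct laws.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Here $E=1$, and we put $f=\xi-R_0$. Since $R_0\in\cK_0$, it satisfies \eqref{eq:necessary}, and it satisfies \eqref{eq:vanish} for every $\beta>0$. So each of these conditions holds for $f$ if and only if it holds for $\xi$. Part (i) is now Lemma~\ref{lem:even} with $\beta=-\eta$.

For (ii), Lemma~\ref{lem:integrable} shows that every $\xi\in\cX$ with a solution belongs to the linear subspace
\[
 \mathcal L=\Big\{\xi\in\cX:\int_0^1\|P_t\xi\|_{L^1}^n\,dt<\infty\Big\}.
\]
By Fatou's lemma, $\mathcal L$ is a countable union of closed sets. Consider
\begin{equation}\label{eq:xistar}
 \xi_*=\sum_{j\ge1}j^{-1/n}4^{j/n}\cos(2^jx_1)\in\cB^{-2/n}\subset\cX .
\end{equation}
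Testing against $\cos(2^jx_1)$ gives $\|P_t\xi_*\|_{L^1}^n\gtrsim4^j/j$ for $t\le4^{-j}$. Since $\sum1/j=\infty$, we have $\xi_*\notin\mathcal L$. A proper subspace has empty interior, so $\mathcal L$ is meagre.

For (iii), fix $k_0$ and $j\in\N$. Apply Lemma~\ref{lem:iterate} with $f_k=f+\psi_k$, where $\psi_{k_0}=j$. The function $\psi_{k+1}$ is the function $w_{N_k}$ given by Lemma~\ref{lem:conc} for $\psi=\psi_k$ and $\eps=\eps_k=\eps_1k^{-1/(n-1)}$. Since $a=\kappa_n$ is deterministic, so are the $\psi_k$. By \eqref{eq:shrink}, for large $N_k$ the numbers $x_k=\|\psi_k\|_{-\mu}$ satisfy
\[
 x_{k+1}\le\max\Big(\eps_k,\frac{x_k}{1+c\eps_k^{n-1}}\Big)+2^{-k}.
\]
Fix $\delta>0$. For large $k$, the numbers $y_k=(x_k-\delta)_+$ satisfy $y_{k+1}\le y_k/(1+c\eps_k^{n-1})+2^{-k}$. Since $\sum\eps_k^{n-1}=\infty$, they tend to $0$. Hence $x_k\to0$.

So the costs tend to $0$, and $R_0+f_k\to\xi$ in $\cB^{-\mu}$. Lemma~\ref{lem:iterate} gives adapted solutions in $\cB^{-\mu}$ with initial value $\xi$. By \eqref{eq:close}, they approach $X^{\xi+j}$ at positive times as $k_0\to\infty$. Varying $j$ gives infinitely many laws, as in the proof of Theorem~\ref{thm:odd}.
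\end{proof}

\subsection{Summary}\label{sec:summary}

The table collects Theorems~\ref{thm:wp}, \ref{thm:odd} and \ref{thm:even} for $\eta<1-d/2$. \emph{Existence} means that every initial value in the space has a solution in the space. \emph{Uniqueness} means that no initial value has two distinct maximal solutions in the space.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|l|}
\hline
space & degree & existence & uniqueness\\
\hline\hline
$\cB^\eta$ & $n$ odd & for all $\eta$ & iff $\eta>-2/n$\\
$\cB^\eta$ & $n$ even & iff $\eta>-2/n$ & iff $\eta>-2/(n-1)$\\
\hline
$\cC^\eta$ & $n$ odd & for all $\eta$ & iff $\eta\ge-2/n$\\
$\cC^\eta$ & $n$ even & iff $\eta\ge-2/n$ & holds for $\eta>-2/(n-1)$, fails for $\eta<-2/(n-1)$\\
\hline
\end{tabular}
\end{center}

In the scale of \cite{EJS}, existence and uniqueness therefore hold together if and only if $\eta\ge-2/n$. One entry is not decided here: uniqueness in $\cC^{-2/(n-1)}$ for even $n$, a space in which existence already fails. We also do not treat the remaining subcritical pairs $(d,n)=(3,4),(4,2),(5,2)$, for which $V$ itself lies outside $\cC^{-2/n}$.

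\begin{thebibliography}{99}
\bibitem{AGV} A.~Agresti, F.~Germ and M.~Veraar, An optimal local theory for reaction-diffusion equations driven by non-trace-class noise, arXiv:2606.07417.
\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{CC} R.~Catellier and K.~Chouk, Paracontrolled distributions and the 3-dimensional stochastic quantization equation, \emph{Ann. Probab.} 46 (2018).
\bibitem{CLY} Z.~Chen, S.~Liu and Z.~Yin, Uniqueness and non-uniqueness of smooth solutions to the incompressible Navier-Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$, arXiv:2611.25612.
\bibitem{CDP} A.~Cheskidov, M.~Dai and S.~Palasek, Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations, arXiv:2511.09556.
\bibitem{CM} I.~Chevyrev and H.~Mirsajjadi, Subcritical non-linear heat equations via spectral gap, arXiv:2608.28317.
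\bibitem{COW} I.~Chevyrev, T.~Oh and Y.~Wang, Norm inflation for the cubic nonlinear heat equation above the scaling critical regularity, arXiv:2205.14488.
\bibitem{CP} M.~P.~Coiculescu and S.~Palasek, Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data, arXiv preprint, 2025.
\bibitem{DPD} G.~Da Prato and A.~Debussche, Strong solutions to the stochastic quantization equations, \emph{Ann. Probab.} 31 (2003).
\bibitem{DP} G.~Y.~Diebou and N.~C.~Phuc, Optimal global well-posedness for semilinear heat equations, arXiv:2610.27365.
\bibitem{DY} H.~Dong and K.~Yamazaki, Remarks on the convex integration technique applied to singular stochastic partial differential equations, arXiv:2601.09990.
\bibitem{EJS} W.~E, A.~Jentzen and H.~Shen, Renormalized powers of Ornstein-Uhlenbeck processes and well-posedness of stochastic Ginzburg-Landau equations, arXiv preprint, 2013; \emph{Nonlinear Anal.} 142 (2016).
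\bibitem{FS} C.~Fefferman and E.~M.~Stein, $H^p$ spaces of several variables, \emph{Acta Math.} 129 (1972).
\bibitem{Hairer} M.~Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014).
\bibitem{HLR} M.~Hairer, K.~L\^e and T.~Rosati, The Allen-Cahn equation with generic initial datum, \emph{Probab. Theory Related Fields} 186 (2023).
\bibitem{HW} A.~Haraux and F.~B.~Weissler, Non-uniqueness for a semilinear initial value problem, \emph{Indiana Univ. Math. J.} 31 (1982).
\bibitem{JP} A.~Jagannath and N.~Perkowski, A simple construction of the dynamical $\Phi^4_3$ model, arXiv:2108.13335.
\bibitem{KT} H.~Koch and D.~Tataru, Well-posedness for the Navier-Stokes equations, \emph{Adv. Math.} 157 (2001).
\bibitem{KY} H.~Kozono and M.~Yamazaki, Semilinear heat equations and the Navier-Stokes equation with distributions in new function spaces as initial data, \emph{Comm. Partial Differential Equations} 19 (1994).
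\bibitem{MW2} J.-C.~Mourrat and H.~Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, \emph{Ann. Probab.} 45 (2017).
\bibitem{MW3} J.-C.~Mourrat and H.~Weber, The dynamic $\Phi^4_3$ model comes down from infinity, \emph{Comm. Math. Phys.} 356 (2017).
\bibitem{Torebek} B.~T.~Torebek, Nonuniqueness and failure of positivity preservation for doubly critical semilinear heat equations, arXiv:2610.40315.
\bibitem{TW} P.~Tsatsoulis and H.~Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).
\bibitem{Weissler} F.~B.~Weissler, Existence and non-existence of global solutions for a semilinear heat equation, \emph{Israel J. Math.} 38 (1981).
\end{thebibliography}

\end{document}
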